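\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\bD{{\mathbf D}}
\def\bE{{\mathbf E}}
\def\bN{{\mathbf N}}
\def\CC{{\mathbb C}}
\def\Ca{{\rm Ca}}
\def\Rm{{\rm Rm}}
\def\vol{\mathop{\rm vol}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\ddb{i\partial\bar\partial}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\title{Extremal K\"ahler metrics and stability of the curvature tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Main Results}

This paper turns the uniqueness of extremal K\"ahler metrics into a two-sided estimate for the full curvature tensor. We show that the excess of the Calabi energy over its minimum is comparable to the square of a second order distance to the extremal metrics. As a consequence, we find the sharp order of magnitude of the region in which a metric of almost minimal energy can degenerate.

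Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, scaled so that $\int_M\omega^n=1$. Let $G$ be the identity component of its group of holomorphic transformations. The Calabi energy of a K\"ahler metric $\omega'\in[\omega]$ is
\[
\Ca(\omega')=\int_M(s(\omega')-\underline s)^2\,\omega'^n,
\]
where $s$ is the scalar curvature and $\underline s$ is its average. Its critical points are the extremal metrics \cite{Ca82}.

To compare $\omega'$ with $\omega$, write the Hermitian metrics as $g'(x,y)=g(Ax,y)$. Then $A^{-1/2}$ is an isometry from $(T^{1,0}M,g)$ to $(T^{1,0}M,g')$. Denote by $\Rm$ the curvature tensor of $g$, and by $\Rm'$ that of $g'$ pulled back by this isometry. Set $\varrho=\min(1,|\log A|)$ and
\[
\bD(\omega',\omega)^2=\int_M|\Rm'-\Rm|^2\,\omega'^n+\int_M\varrho^2\,(\omega+\omega')^n .
\]
Our main result is

\begin{theo}\label{th:main}
Let $\omega$ be extremal. There is a constant $C=C(M,\omega)$ such that for every K\"ahler metric $\omega'\in[\omega]$ one can find $\sigma\in G$ with
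\[
C^{-1}\,\bD(\sigma^*\omega',\omega)^2\le \Ca(\omega')-\Ca(\omega)\le C\,\bD(\sigma^*\omega',\omega)^2 .
\]
The second inequality holds for every $\sigma\in G$.
\end{theo}

Nothing is assumed about $\omega'$: there is no smallness condition, no symmetry, and no bound on its curvature, entropy or Sobolev constant. If $\omega'$ is also extremal, we may exchange the two metrics to see that their energies agree, and so $\sigma^*\omega'=\omega$. This is the uniqueness theorem of Chen and Tian \cite[Theorem 1.1]{CT}. If $\omega$ has constant scalar curvature, we obtain, after a holomorphic transformation,
\[
\|\Rm'-\Rm\|_{L^2(\omega'^n)}\le C\,\|s(\omega')-\underline s\|_{L^2(\omega'^n)} .
\]

Before \cite{CT}, uniqueness had been proved in important cases by Calabi, Bando and Mabuchi \cite{BM}, Chen \cite{Ch00} and Donaldson \cite{Do01}. Ross and Witt Nystr\"om \cite{RWN} later found counterexamples to the partial regularity on which the approach of \cite{CT} rests. Complete proofs of uniqueness were given by Berman and Berndtsson \cite{BB} and by Chen, P\u aun and Zeng \cite{CPZ}. For the fact that extremal metrics minimize the Calabi energy, see \cite{Do05,Ch09}.

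The quantitative results that we know of are of a different kind. Calabi's second variation formula \cite{Ca85} covers metrics that are already close to $\omega$ in a smooth topology. Tosatti and Weinkove \cite{TW} studied small Calabi energy under a priori bounds. The coercivity theorems of Berman, Darvas and Lu \cite{BDL2} and He \cite{He} bound the potential in terms of the K-energy. For surfaces with a constant scalar curvature metric, Li and Wang \cite{LW} recently deduced an entropy bound from small Calabi energy and applied it to the Calabi flow.

When $n\ge3$, small Calabi energy gives no entropy bound, because a long neck inside a small ball costs almost no energy (see Section 6). This is the reason for the truncation in $\varrho$. Our second result shows that such degenerations are as small as scaling predicts.

\begin{theo}\label{th:Lp}
Let $2\le p<\infty$ and $p(n-2)\le 2n$. In Theorem \ref{th:main}, replace $\omega'$ by $\sigma^*\omega'$. Then
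\[
\Big(\int_M\varrho^p\,(\omega+\omega')^n\Big)^{2/p}\le C(M,\omega,p)\,\big(\Ca(\omega')-\Ca(\omega)\big).
\]
If $p(n-2)>2n$, this estimate fails on every extremal manifold, however $\sigma$ is chosen.
\end{theo}

\begin{coro}\label{co:excision}
Let $n\ge3$ and $0<t\le1$, and write $\Ca(\omega')-\Ca(\omega)=r^{2n-4}$. There is an open set $Z\subset M$ with smooth boundary such that
\[
e^{-t}\omega\le\sigma^*\omega'\le e^t\omega\quad\text{on }M\setminus Z,
\]
and such that, for both $\omega$ and $\sigma^*\omega'$,
\[
{\rm Vol}(Z)\le Cr^{2n},\qquad {\rm Area}(\partial Z)\le Cr^{2n-1},\qquad C=C(M,\omega,t).
\]
\end{coro}

Theorem \ref{th:Lp} comes from a nonlinear version of the Sobolev embedding of $W^{2,2}$. It includes the critical exponent and holds for any background metric.

\begin{theo}\label{th:sobolev}
Let $\omega$ be any K\"ahler metric on $M$, and let $2\le p<\infty$ with $p(n-2)\le2n$. For every K\"ahler metric $\omega'\in[\omega]$,
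\[
\Big(\int_M\varrho^p\,(\omega+\omega')^n\Big)^{1/p}\le C(M,\omega,p)\,\bD(\omega',\omega).
\]
\end{theo}

Our constants are not explicit, and Theorem \ref{th:main} says nothing about classes with no extremal metric.

We now describe the proofs. In Section 2 we use two integral identities to show that the excess of energy equals $\bD^2$, up to an error controlled by $\bD$ and the volume form of $\omega'$. Section 3 contains the proof of Theorem \ref{th:sobolev}. No Sobolev inequality is available for $\omega'$. Instead we use auxiliary Monge--Amp\`ere equations, an idea of Chen and Cheng \cite{CC}, which we localize at the scale of the degeneration. We also use truncation of Sobolev functions, as Friesecke, James and M\"uller did in \cite{FJM}.

It then remains to estimate the volume form. In Section 4 we subtract a Busemann function from the K-energy. This allows us to treat metrics that are not invariant under the extremal vector field, and it builds on Chen's use of parallel geodesic rays \cite{Ch09}. In Section 5 we prove the estimate near the extremal metrics by a compactness argument in the style of Bianchi and Egnell \cite{BE}. We pass to all metrics by a continuity argument along the weak Calabi flow. A flow is used in a similar way for the Sobolev inequality in \cite{DEFFL}.

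\section{The Calabi Energy and the Curvature Tensor}

We write $\omega_u=\omega+\ddb u$, $\Delta={\rm tr}_\omega\,\ddb$ and $s={\rm tr}_\omega{\rm Ric}$. Norms, covariant derivatives and $\vol$ refer to $\omega$, and $\|\cdot\|$ is the norm of $L^2(\omega^n)$. The Laplacian of $\omega'$ is $\Delta'$. Positive constants $c,C$ depend only on $(M,\omega)$ and $p$, and $C_n$ depends only on $n$.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A$. Put
\[
F=\det A,\qquad \mu=(\omega+\omega')^n,\qquad h=\|\sqrt F-1\|,\qquad
\Psi=\sum_i\log\frac{1+\lambda_i}{2\sqrt{\lambda_i}} .
\]
Then $\min(1,\Psi)$ is comparable to $\varrho^2$. The two metrics are uniformly equivalent where $\Psi\le1$ or $\varrho<1$.

\begin{lemm}\label{le:hel}
We have $C_n^{-1}h^2\le\int_M\varrho^2\mu\le C_nh^2$.
\end{lemm}

\begin{proof}
Since $e^{-\Psi}\mu=2^n\sqrt F\,\omega^n$ and $\mu(M)=2^n$, we have $\int(1-e^{-\Psi})\mu=2^{n-1}h^2$.
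\end{proof}

The proof applies to any two uniformly positive closed forms in $[\omega]$ with bounded coefficients. Next, write $\bD=\bD(\omega',\omega)$ and introduce the measure
\[
\nu=|\Rm'-\Rm|\,\omega'^n+\varrho\,\mu .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:nu}
\int_M|f|\,\nu\le 2\bD\,\|f\|_{L^2(\mu)} .
\end{equation}
The following is a variant of the second order computation in \cite{Yau}.

\begin{lemm}\label{le:bochner}
We have $|\Delta'\log F|\,\omega'^n\le C\nu$ and
\[
\Delta'\Psi\;\omega'^n\ge c\,{\bf 1}_{\{\varrho<1\}}|\nabla g'|^2\omega^n-C\varrho\,\nu .
\]
In particular, $\int_{\{\varrho<1\}}|\nabla g'|^2\omega^n\le Ch\bD$.
\end{lemm}

\begin{proof}
Take normal coordinates for $g$ in which $g'$ is diagonal at the given point. Let $R$ and $R'$ denote the coordinate components of the two curvature tensors, and set
\[
a_i=\sum_k\frac{R_{i\bar ik\bar k}}{\lambda_k},\qquad b_i=\sum_k\frac{R'_{i\bar ik\bar k}}{\lambda_i\lambda_k}.
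\]
Then $|a_i-b_i|\le C|\Rm'-\Rm|+C\sum_k|\lambda_k^{-1}-1|$, so $|a_i-b_i|\,\omega'^n\le C\nu$. The first claim follows from $\Delta'\log F=\sum_i(a_i-b_i)$.

Up to a constant, $\Psi=\log\det(g+g')-\frac12\log\det g-\frac12\log\det g'$. Using
\[
\partial_k\partial_{\bar k}g_{i\bar i}=-R_{i\bar ik\bar k},\qquad
\partial_k\partial_{\bar k}g'_{i\bar i}=-R'_{i\bar ik\bar k}+\sum_j\lambda_j^{-1}|\partial_kg'_{i\bar j}|^2,
\]
we obtain
\[
\Delta'\Psi=\sum_{i,j,k}\frac{|\partial_kg'_{i\bar j}|^2}{\lambda_j\lambda_k(1+\lambda_i)(1+\lambda_j)}
+\frac12\sum_i\frac{\lambda_i-1}{\lambda_i+1}\,(a_i-b_i).
\]
This gives the second claim. For the third, integrate and use (\ref{eq:nu}) and Lemma \ref{le:hel}.
\end{proof}

\begin{prop}\label{pr:garding}
If $\omega$ is extremal, then every K\"ahler metric $\omega'\in[\omega]$ satisfies
\[
\big|\Ca(\omega')-\Ca(\omega)-\bD^2\big|\le Ch\bD .
\]
\end{prop}

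\begin{proof}
Let $U=\sqrt F\,\Rm'-\Rm$. By Lemma \ref{le:hel}, $h\le C\bD$ and $\big|\|U\|-\bD\big|\le Ch$. By Chern--Weil theory, the integral of $|\Rm|^2-s^2$ depends only on the K\"ahler class (\cite{Ca82}, \cite[Chapter 4]{Sz}). Hence, with the real inner product on tensors,
\begin{equation}\label{eq:cw}
\Ca(\omega')-\Ca(\omega)=\|U\|^2+2\int_M\langle U,\Rm\rangle\,\omega^n .
\end{equation}
We must show that the last integral is $O(h\bD)$.

Put $\alpha=g'-g$. The curvature of $g'$ is
\[
R'_{i\bar jk\bar l}=-\nabla_{\bar l}\nabla_k\alpha_{i\bar j}
+g'^{a\bar b}\,\nabla_k\alpha_{i\bar b}\,\nabla_{\bar l}\alpha_{a\bar j}+R_i{}^a{}_{k\bar l}\,g'_{a\bar j}.
\]
On the other hand, $R'$ is obtained from $\Rm+U$ by a linear map that depends smoothly on $A$ and is the identity when $\alpha=0$. Therefore, on $\{\varrho<1\}$,
\begin{equation}\label{eq:lin}
U=L\alpha+O\big(|\nabla\alpha|^2+\varrho^2+\varrho|U|\big),
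\end{equation}
where the linear operator $L$ is $-\bar\nabla\nabla$ plus a term of order zero. Since $\omega$ is a critical point of $\Ca$, differentiating (\ref{eq:cw}) along $g+t\alpha$ gives
\begin{equation}\label{eq:crit}
\int_M\langle\alpha,L^*\Rm\rangle\,\omega^n=0 .
\end{equation}

Let $\zeta$ be a smooth function of $A$ with values in $[0,1]$, equal to $1$ for $\varrho\le\frac12$ and supported in $\{\varrho<1\}$. Then $|\nabla\zeta|\le C|\nabla\alpha|$. Integrate by parts twice, each time setting aside the term that contains $\nabla\zeta$. This gives
\[
\int_M\zeta\langle L\alpha,\Rm\rangle\,\omega^n=\int_M\zeta\langle\alpha,L^*\Rm\rangle\,\omega^n
+O\Big(\int_{\{\varrho<1\}}(|\nabla\alpha|^2+\varrho^2)\,\omega^n\Big).
\]
By (\ref{eq:crit}), the first term on the right is bounded by $C\int(1-\zeta)|\alpha|\,\omega^n\le C\int\varrho^2\mu$. Thus (\ref{eq:lin}) and the two lemmas give $\int\zeta\langle U,\Rm\rangle\,\omega^n=O(h\bD)$. Finally, $\int(1-\zeta)|U|\,\omega^n\le2\|\varrho\|\,\|U\|\le Ch\bD$.
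\end{proof}

\section{A Sobolev Inequality for K\"ahler Metrics}

Here we prove Theorem \ref{th:sobolev}, so $\omega$ need not be extremal. We may assume that $p>2$. For a constant $\Lambda\ge e$ to be chosen, put $\Omega=\{F\ge\Lambda\}$ and
\[
m=\int_M\varrho^p\mu,\qquad m_1=\int_M\varrho^p\omega^n,\qquad m_0=\int_\Omega\omega'^n .
\]
Note that $m_0\le Cm$. Since $m\le C\bD^2$, the theorem is clear when $m$ is bounded away from zero. So we assume that $m$ is positive and small. Our aim is
\begin{equation}\label{eq:aim}
m^{\frac12+\frac1p}\le C\bD\,m^{\frac12}.
\end{equation}

\begin{lemm}\label{le:moser}
The function $f=\min(1,\Psi)^{(p+2)/8}$ satisfies
\[
\|\nabla f\|^2+m_1^{\frac12+\frac1p}\le C\bD\,m^{\frac12}.
\]
\end{lemm}

\begin{proof}
Multiply the inequality $-\Delta'\Psi\,\omega'^n\le C\varrho\,\nu$ by $(\min(1,\Psi)+t)^{(p-2)/4}$, integrate by parts, and let $t\to0$. The gradient term is supported in $\{\Psi\le1\}$, where the metrics are equivalent. By (\ref{eq:nu}),
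\[
\|\nabla f\|^2\le C\int_M\varrho^{p/2}\nu\le C\bD\,m^{1/2}.
\]
Also $\|f\|^2\le C\int\varrho^{1+p/2}\mu\le C\bD\,m^{1/2}$. The condition $p(n-2)\le2n$ ensures that $W^{1,2}(M,\omega)$ embeds in $L^{4p/(p+2)}$. Since $f^{4p/(p+2)}$ is comparable to $\varrho^p$, the lemma follows.
\end{proof}

The next lemma reduces all the mixed volumes in $\mu$ to the two pure ones.

\begin{lemm}\label{le:mixed}
There is $C_0$, independent of $\Lambda$, such that $m\le C_0(m_0+\Lambda m_1)$.
\end{lemm}

\begin{proof}
Write $\omega'=\omega_u$. Let $Y=\{|\omega'-\omega|>\eta\}$, where $\eta>0$ is small and depends only on $n$. Then $\mu(Y)\le Cm$ and $\vol Y\le Cm_1$. The function $f={\bf 1}_{M\setminus Y}\Delta u$ satisfies $|f|\le C\varrho$. Its mean is $\underline f=-\int_Y\Delta u\,\omega^n=O(m)$. Solve $\Delta v=f-\underline f$ with $\|v\|^p_{W^{2,p}}\le Cm_1$.

We use the truncation theorem (\cite{Liu}, \cite[Appendix]{FJM}): for $v\in W^{2,p}$ and $t>0$ there is $\phi$ with
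\[
\|\phi\|_{W^{2,\infty}}\le t,\qquad \vol\{\phi\ne v\}\le Ct^{-p}\|v\|^p_{W^{2,p}}.
\]
It carries over to $M$ by a partition of unity. We obtain $\phi$ with $|\ddb\phi|\le\eta/2$ such that $O=\{\phi\ne v\}$ has volume at most $Cm_1$.

Let $\tilde\varrho$ be the function $\varrho$ of the pair $(\omega',\omega_\phi)$, and let $F_\phi=\omega_\phi^n/\omega^n$. Lemma \ref{le:hel} for this pair gives
\[
\int_M\tilde\varrho^2\mu\le C_n\int_M\big(\sqrt F-\sqrt{F_\phi}\big)^2\omega^n .
\]
Almost everywhere outside $Y\cup O$ we have $\Delta u-\Delta\phi=\underline f$. Expanding the determinants, we get $|F-F_\phi|\le|\underline f|+C_n\eta\,\tilde\varrho$ there. For small $\eta$ the last term is absorbed on the left, and so
\[
\int_M\tilde\varrho^2\mu\le Cm^2+C\int_{Y\cup O}(1+F)\,\omega^n\le C(m^2+\Lambda m_1+m_0).
\]
Now $\tilde\varrho\ge c$ on $Y$, and $m\le\mu(Y)+Cm_1$. As $m$ is small, we can absorb $m^2$.
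\end{proof}

\begin{lemm}\label{le:barrier}
One can choose $\Lambda$ so that, if $m$ is small and $m\le2C_0m_0$, then $m^{1-1/n}\le C\bD\,m^{1/2}$.
\end{lemm}

\begin{proof}
Put $r=Nm^{1/2n}$. We shall fix a large $N$, then $\Lambda$, and then take $m$ so small that $r$ is small. The constants $c,C$ below do not depend on $N$ or $\Lambda$.

We claim that there are a smooth function $\varphi\le0$ and a set $\Omega'\subset\Omega$ such that
\begin{enumerate}
\item $\chi=Cr^{-2}\omega+\ddb\varphi\ge0$ on $M$, and $\chi^n\ge c\,m^{-1}\omega'^n$ on $\Omega'$;
\item the set $\Omega'\cap\{\log F+\varphi>2\}$ has $\omega'^n$-measure at least $m_0/4$.
\end{enumerate}
Suppose this is so. Let $W=\{\log F+\varphi>t\}$ for a regular value $t\in[1,2]$. Then $F>e$ on $W$, so $\mu(W)\le Cm$. The divergence theorem, Lemma \ref{le:bochner}, (\ref{eq:nu}) and the arithmetic-geometric mean inequality give
\[
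0\ge\int_W\Delta'(\log F+\varphi)\,\omega'^n\ge-C\bD\,m^{1/2}-Cr^{-2}m+c\,m^{-1/n}m_0 .
\]
Since $r^{-2}m=N^{-2}m^{1-1/n}$ and $m\le2C_0m_0$, the lemma follows for large $N$.

To prove the claim, cover $M$ by closed coordinate balls $B_j$ of radius $r$ whose triples have bounded overlap. Put
\[
\beta_j=\int_{\Omega\cap B_j}\omega'^n,\qquad \Omega_j=\{x\in\Omega\cap B_j:\ \beta_jF(x)\le m^2r^{-2n}\}.
\]
Then $\sum_j\beta_j\le Cm$. There are two cases.

\smallskip\noindent{\it Case 1: $\Omega'=\bigcup_j\Omega_j$ has $\omega'^n$-measure at least $m_0/2$.}
Rescale $B_j$ to the unit ball. The measure $m^{-1}{\bf 1}_{\Omega_j}\omega'^n$ then has a density whose squared $L^2$ norm is at most
\[
Cr^{2n}m^{-2}\int_{\Omega_j}F^2\omega^n\le C.
\]
Majorize it by a smooth positive density of bounded $L^2$ norm. Let $v_j$ be the smooth plurisubharmonic function on $\{|z|\le3\}$ with this Monge--Amp\`ere density and zero boundary values \cite{CKNS}. The $L^\infty$ estimate for densities in $L^2$ \cite{Ko} gives $-C_1\le v_j\le0$.

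Let $q=(C_1+1)(|z|^2-4)$ and $\varphi_j=\widetilde{\max}(v_j,q)-q$, where $\widetilde{\max}$ is a regularized maximum. Then $\varphi_j$ is uniformly bounded, has compact support in $3B_j$, and equals $v_j-q$ on $B_j$. Hence $\varphi=\sum_j\varphi_j-C$ satisfies (1) and $-C\le\varphi\le0$. Property (2) holds for large $\Lambda$.

\smallskip\noindent{\it Case 2: $\Omega'=\Omega\setminus\bigcup_j\Omega_j$ has $\omega'^n$-measure at least $m_0/2$.}
By Yau's theorem \cite{Yau} there is a smooth K\"ahler potential $\psi$ with $\sup\psi=0$ and $\omega_\psi^n\ge(2m_0)^{-1}\omega'^n$ on the compact set $\Omega$. Put $\psi_j=\sup_{B_j}\psi$.

In coordinates centered at $B_j$, the function $\sup_{|z|\le t}(\psi+C|z|^2)$ is convex in $\log t$. It is bounded at fixed radii because $\|\psi\|_{L^1}\le C$. So its slope in $\log t$ is bounded for small $t$, and $\psi\le\psi_j+C$ on any fixed multiple of $B_j$. In particular $|\psi_j-\psi_k|\le C$ for neighboring balls. H\"ormander's estimate \cite[Section 4.4]{Ho}, applied after rescaling, gives a uniform $\alpha>0$ with
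\[
\int_{B_j}e^{-3\alpha(\psi-\psi_j)}\omega^n\le Cr^{2n}.
\]
Take a partition of unity $\zeta_j$ subordinate to the balls $2B_j$, with $|\nabla^2\zeta_j|\le Cr^{-2}$. Set $\varphi=\alpha(\psi-\sum_j\psi_j\zeta_j-C)\le0$. Then (1) holds, and $\int_{B_j}e^{-3\varphi}\omega^n\le Cr^{2n}$.

At a point of $\Omega'\cap B_j$ where $\log F+\varphi\le2$, we have
\[
F=F^3\cdot F^{-1}\cdot F^{-1}\le e^{6-3\varphi}\cdot\Lambda^{-1}\cdot\beta_jr^{2n}m^{-2}.
\]
Integrate and sum over $j$. These points have total $\omega'^n$-measure at most $C\Lambda^{-1}r^{4n}m^{-1}=C\Lambda^{-1}N^{4n}m$. This gives (2) for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sobolev}]
Fix $\Lambda$ as in Lemma \ref{le:barrier}. If $m\le2C_0m_0$, that lemma gives (\ref{eq:aim}), since $1-\frac1n\le\frac12+\frac1p$. Otherwise $m\le2C_0\Lambda m_1$ by Lemma \ref{le:mixed}, and (\ref{eq:aim}) follows from Lemma \ref{le:moser}.
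\end{proof}

\section{The K-energy and a Busemann Function}

From now on $\omega$ is extremal. Let $\cH$ be the space of smooth K\"ahler potentials. The K-energy is $\bE=H+K_0$. Here
\[
H(u)=\int_M\Phi(\omega_u^n/\omega^n)\,\omega^n,\qquad \Phi(x)=x\log x-x+1,
\]
is the entropy, and $K_0$ is the primitive of $\underline s\,\omega_u^n-n\,{\rm Ric}(\omega)\wedge\omega_u^{n-1}$ that vanishes at $0$. Let $I$ be the corresponding primitive of $\omega_u^n$. We use the following known facts.

\begin{enumerate}
\item[(F1)] (\cite{CaCh,Da15,Da17}) For $k=1,2$, the completion of $\cH$ for the $L^k$ Mabuchi distance $d_k$ is the finite energy class $\cE^k$, and $d_k(u,w)^k$ is comparable to $\int|u-w|^k(\omega_u^n+\omega_w^n)$. Decreasing approximations converge in $d_k$. The space $(\cE^2,d_2)$ is CAT(0). Its geodesics are upper envelopes of subgeodesics, so they depend monotonically and concavely on their endpoints. The functional $I$ is affine along them. If $u,w$ have bounded Laplacian, the geodesic from $u$ to $w$ on $[0,T]$ has bounded initial velocity $q$, and
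\[
T\|q\|_{L^2(\omega_u^n)}=d_2(u,w),\qquad T\int_Mq\,\omega_u^n=I(w)-I(u).
\]
\item[(F2)] (\cite{BB,BBEGZ,BDL1,Ch09}) The functional $K_0$ extends to $\cE^1$, where it is continuous and bounded on bounded sets. On $\cE^2$, $\bE$ is lower semicontinuous and geodesically convex. Every $u\in\cE^2$ is a $d_2$-limit of $u_j\in\cH$ with $H(u_j)\to H(u)$. A $d_2$-bounded sequence of bounded entropy has a $d_1$-convergent subsequence. The slope
\[
\ell(u)=\sup_{w\ne u}\frac{(\bE(u)-\bE(w))_+}{d_2(u,w)}
\]
satisfies $\ell(u)^2\le\Ca(\omega_u)$ for $u\in\cH$.
\item[(F3)] (\cite{Ma,St,BDL1}) From every $u\in\cH$ there starts a weak Calabi flow $c_t\in\cE^2$, $t\ge0$. Both $c_t$ and $\bE(c_t)$ are Lipschitz in $t$, and $\ell(c_t)$ is nonincreasing. For almost every $t$, the speed is $\ell(c_t)$ and $\frac d{dt}\bE(c_t)=-\ell(c_t)^2$. The flow does not increase $d_2$. It agrees with the smooth flow $\dot u=s(\omega_u)-\underline s$ as long as the latter exists.
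\item[(F4)] (\cite{DR,Da17}) For $u,w\in\cH$, the largest $\omega$-plurisubharmonic function $P(u,w)$ below $\min(u,w)$ has bounded Laplacian. Its Monge--Amp\`ere measure is carried by $\{P(u,w)=\min(u,w)\}$.
\end{enumerate}
Recall also that two functions with bounded Laplacian have the same Hessian almost everywhere on the set where they agree.

For $\sigma\in G$, define $\sigma\cdot u$ by $\omega_{\sigma\cdot u}=\sigma^*\omega_u$ and $I(\sigma\cdot u)=I(u)$. Thus $\sigma\cdot u=\sigma\cdot0+\sigma^*u$. This map is an isometry of $\cE^2$ and changes $\bE$ by a constant. Put
\[
\theta=s(\omega)-\underline s,\qquad \xi=\nabla^{1,0}\theta,\qquad a=\|\theta\|,\qquad b=\max|\theta|,
\]
and let $\sigma_z=\exp\re(z\xi)$ for $z\in\CC$. The transformations $\sigma_{it}$, $t$ real, preserve $\omega$. We call a function {\it invariant} if they preserve it. The curve $o_t=\sigma_t\cdot0$ is both a geodesic of speed $a$ and a smooth Calabi flow, and $\bE(o_t)=-a^2t$. Define
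\[
B(u)=\lim_{T\to\infty}a\,\big(d_2(u,o_T)-aT\big),\qquad \bN=\bE-B .
\]
Let $\gamma^T$ be the geodesic from $u$ to $o_T$ on $[0,T]$. By \cite[Chapter II.8]{BH}, $B$ is convex and $a$-Lipschitz, and $\gamma^T$ converges to a ray $\gamma$ of speed $a$ with $B(\gamma_t)=B(u)-a^2t$.\footnote{If $a=0$, then $B=0$, $\gamma_t=u$, and all assertions about $B$ below are trivial.} By (F2), $\bE(\gamma_t)\le\bE(u)-a^2t$. Hence $\ell(u)\ge a$ whenever $\bE(u)<\infty$, and we set
\[
\epsilon(u)=\sqrt{\ell(u)^2-a^2}.
\]
For $u\in\cH$ we have $\epsilon(u)^2\le\Ca(\omega_u)-\Ca(\omega)$.

\begin{lemm}\label{le:slope}
If $\bE(u)$ and $\ell(u)$ are finite, then for all $w\in\cE^2$,
\begin{equation}\label{eq:slope}
\bN(u)-\bN(w)\le\sqrt2\,\epsilon(u)\,d_2(u,w).
\end{equation}
Moreover $\bN\ge0$, and $\bN$ is unchanged by $G$ and by adding constants.
\end{lemm}

\begin{proof}
Put $d=d_2(u,w)$ and $\beta=B(w)-B(u)$. For $t>0$ we have $a\,d_2(w,\gamma_t)\ge\beta+a^2t$, and therefore $d_2(w,\gamma_t)^2\ge a^2t^2+2t\beta$. Let $y$ be the midpoint of $w$ and $\gamma_t$. The CAT(0) inequality gives $4d_2(u,y)^2\le2d^2+a^2t^2-2t\beta$. By convexity,
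\begin{align*}
\bE(w)-\bE(u)-a^2t&\ge2(\bE(y)-\bE(u))\ge-2\ell(u)\,d_2(u,y)\\
&\ge-\frac{t\,\ell(u)^2}2-\frac{d^2}t-\frac{a^2t}2+\beta .
\end{align*}
Thus $\bN(u)-\bN(w)\le t\epsilon(u)^2/2+d^2/t$. Optimizing in $t$ gives (\ref{eq:slope}). Taking $u=0$ gives $\bN\ge\bN(0)=0$.

For $\sigma\in G$ and a constant $c$, the ray $\sigma\cdot o_t+c$ is a smooth Calabi flow. By (F3) it stays at bounded distance from $o_t$. Busemann functions of asymptotic rays differ by a constant, so $\bN(\sigma\cdot u+c)$ and $\bN(u)$ differ by a constant independent of $u$. Both have infimum $0$, so they are equal.
\end{proof}

We now show that $B$ behaves like a term of lower order. For $y\in\cH$, the function $\theta_y=\theta+\xi y$ is a complex potential of $\xi$ with respect to $\omega_y$. Integration by parts shows that $\int\theta_y^2\,\omega_y^n=a^2$. So for a smooth path $y_t$, the squared speed of $\sigma_{\pm t}\cdot y_t$ is
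\begin{equation}\label{eq:speed}
a^2\pm2\int_M\dot y\,\re\theta_y\;\omega_y^n+\int_M\big(\dot y^2+(\im\theta_y)^2\big)\,\omega_y^n .
\end{equation}

\begin{lemm}\label{le:concave}
On bounded $\omega$-plurisubharmonic functions, both $bI+B$ and $bI-B$ are nondecreasing, and concave along line segments.
\end{lemm}

\begin{proof}
For invariant $y\in\cH$, the function $\theta_y$ is real and has the same range as $\theta$. On such potentials, the derivative of $\int f\theta_y\,\omega_y^n$ in the direction $f'$ is $-\int\theta_y\re\langle\bar\partial f,\bar\partial f'\rangle_{\omega_y}\omega_y^n$. Thus $\theta_y\,\omega_y^n$ has a primitive $I_\theta$ with $I_\theta(0)=0$, and $bI\pm I_\theta$ are nondecreasing and concave.

Let $u\in\cH$ be invariant. Applying (\ref{eq:speed}) to $y_t=(1-t/T)u$ gives
\[
a\,\big(d_2(u,o_{\pm T})-aT\big)\le\mp I_\theta(u)+O(1/T).
\]
By the triangle inequality, the two left sides have nonnegative sum. Hence
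\begin{equation}\label{eq:Binv}
B(u)=-I_\theta(u)\qquad\text{for invariant }u\in\cH .
\end{equation}
Take decreasing smooth approximations and average them over the compact closure of $\{\sigma_{it}\}$. This proves the lemma for bounded invariant potentials.

Now let $u\in\cH$ be arbitrary, with ray $\gamma$. By (F1), $|\gamma_t-o_t|\le\sup|u|$ and $I(\gamma_t)=I(u)$. The map $(z,x)\mapsto\sigma_z(x)$ pulls $\omega$ back to $\omega+\ddb\,o_{\re z}$. Therefore
\[
u_z=\sigma_{-z}\cdot\gamma_{\re z}=\sigma_{-z}^*(\gamma_{\re z}-o_{\re z})
\]
is bounded and $\omega$-plurisubharmonic on $\{\re z>0\}\times M$. For real $t$ we have
\[
I(u_t)=I(u),\qquad B(u_t)=B(u),\qquad \bE(u_t)\le\bE(u).
\]
By (F2), along some sequence $t_k\to\infty$ the functions $u_{t_k}$ converge in $d_1$ to a limit $\hat u$. Being uniformly bounded, they converge in $d_2$. So $I(\hat u)=I(u)$ and $B(\hat u)=B(u)$.

We claim that $\hat u$ is invariant. Since $\gamma_t$ is convex in $t$ and $|\dot o_t|\le b$, it is uniformly Lipschitz in $t\ge1$. So for smooth $\chi\ge0$, the function $z\mapsto\int\chi u_z\,\omega^n$ is bounded, subharmonic, and uniformly Lipschitz for $\re z\ge1$. Its translates by $t_k$ subconverge to a bounded subharmonic function on $\CC$, which must be constant. At $z=it$ this limit equals $\int\chi\,\sigma_{-it}^*\hat u\;\omega^n$. The claim follows.

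For finitely many $u$ we may use the same sequence $t_k$. By (F1), $\hat u$ then depends monotonically and concavely on $u$. So the lemma on $\cH$ follows from the invariant case. It extends to bounded potentials by decreasing approximation.
\end{proof}

Write $\bN=H+K$, where $K=K_0-B$. Let $\cH'$ be the set of potentials $u$ for which $\omega_u$ is bounded and uniformly positive. Put $\mu_u=(\omega+\omega_u)^n$ and
\[
J(u,w)=\int_M(u-w)(\mu_w-\mu_u)\ \ge\ \|\bar\partial(u-w)\|^2 .
\]

\begin{lemm}\label{le:lower}
The functional $K$ is $C^1$ along segments in $\cH'$. Its derivative $dK_u$ is a measure with $|dK_u|\le C\mu_u$, and $dK_0=0$. For $u,w\in\cH'$:
\begin{enumerate}
\item if $\omega_w\le2\omega$, then $|K(u)-K(w)|\le CJ(u,w)+C\|\bar\partial w\|\,J(u,w)^{1/2}$;
\item if $u\le w$, the total variation of $dK_u-dK_w$ is at most $C\mu_w(\{u<w\})$.
\end{enumerate}
Here and below, $dK_0$ means the derivative of $K$ at the potential $0$.
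\end{lemm}

\begin{proof}
By Lemma \ref{le:concave}, $B$ is both semiconcave and semiconvex on finite dimensional affine slices of $\cH'$, so it is $C^{1,1}$ there. By monotonicity, its derivative at $u$ is $\beta_u\omega_u^n$ with $|\beta_u|\le b$. Since $B$ is unchanged by constants and is $a$-Lipschitz,
\[
\int_M\beta_u\,\omega_u^n=0,\qquad \|\beta_u\|_{L^2(\omega_u^n)}\le a .
\]
Let $q_T$ be the initial velocity of $\gamma^T$. Concavity of $bI-B$ gives
\[
(bI-B)(\gamma_t^T)-(bI-B)(u)\le\int_M(\gamma^T_t-u)(b-\beta_u)\,\omega_u^n .
\]
Divide by $t$ and let $t\to0$, using (F1) and the convexity of $B$ along $\gamma^T$. We get
\[
-\int_Mq_T\beta_u\,\omega_u^n\ge a^2+B(u)/T.
\]
As $\|q_T\|_{L^2(\omega_u^n)}\to a$, it follows that $q_T\to-\beta_u$ in $L^2(\omega_u^n)$. In particular $\beta_0=-\theta$, so $K$ has zero derivative at $0$. The bound $|dK_u|\le C\mu_u$ is now clear.

Let $\tilde I$ be a primitive of $\mu_u$. By Lemma \ref{le:concave} and direct differentiation of $K_0$, both $C\tilde I+K$ and $C\tilde I-K$ are concave along segments. Hence
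\[
|K(u)-K(w)-dK_w(u-w)|\le CJ(u,w).
\]
If $\omega_w\le2\omega$, the Hessian of $\tilde I$ along the segment from $0$ to $w$ is bounded by a multiple of the Dirichlet form of $\omega$. The same is then true for $K$, so $|dK_w(f)|\le C\|\bar\partial w\|\,\|\bar\partial f\|$. This proves (1).

For (2), let $Y=\{u=w\}$. Almost everywhere on $Y$ we have $\omega_u=\omega_w$, so $\mu_u(M\setminus Y)=\mu_w(M\setminus Y)$. Thus only the contribution of $B$ on $Y$ needs an estimate. By monotonicity of geodesics, the velocity $q_T$ at $u$ is at most that at $w$ on $Y$. Hence $\beta_u\ge\beta_w$ almost everywhere on $Y$, and
\[
\int_Y|\beta_u-\beta_w|\,\omega_u^n=\int_{M\setminus Y}(\beta_w\,\omega_w^n-\beta_u\,\omega_u^n)\le2b\,\mu_w(M\setminus Y).\qedhere
\]
\end{proof}

Let $\cD=\bar\partial\nabla^{1,0}$, acting on complex functions. Let $\cV$ be the finite dimensional space of real parts of functions in $\ker\cD$. It contains the constants.

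\begin{lemm}\label{le:hessian}
There are a continuous quadratic form $Q$ on $W^{2,2}(M)$ and $\kappa\in(0,1)$ such that $Q(v)\ge\kappa\|\Delta v\|^2$ for $v\perp\cV$, and
\[
\bN(\delta v)\ge\tfrac12\delta^2Q(v)+O(\delta^3)\qquad(\delta\to0)
\]
for every finite sum $v$ of real eigenfunctions of $\Delta$.
\end{lemm}

\begin{proof}
The operator $\cT=\frac12(\xi-\bar\xi)$ is self-adjoint and commutes with $\Delta$ and $\cD^*\cD$. Its absolute value $|\cT|$ preserves real functions. Set
\[
Q(v)=\|\cD v\|^2-\langle|\cT|v,v\rangle,\qquad
\Gamma(y)=\int_M\theta\,\big(y-\tfrac12|\bar\partial y|^2\big)\,\omega^n .
\]
The second variation formula for the K-energy gives
\[
\bE(\delta v)=-\Gamma(\delta v)+\tfrac12\delta^2\|\cD v\|^2+O(\delta^3).
\]
The path $y_t=\delta e^{-t|\cT|}v$ converges exponentially to an invariant potential $y_\infty$. We have $B(\sigma_t\cdot y_t)=B(y_t)-a^2t$, and $B$ is $a$-Lipschitz. So (\ref{eq:speed}) and the inequality $ax\le\frac12(a^2+x^2)$ give
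\begin{align*}
B(\delta v)-B(y_\infty)&\le\int_0^\infty\!\!\int_M\Big(\dot y\,\re\theta_y+\tfrac12\dot y^2+\tfrac12|\cT y|^2\Big)\omega_y^n\,dt\\
&=\Gamma(y_\infty)-\Gamma(\delta v)+\tfrac12\delta^2\langle|\cT|v,v\rangle+O(\delta^3).
\end{align*}
By (\ref{eq:Binv}), $B(y_\infty)=-\Gamma(y_\infty)+O(\delta^3)$. This proves the expansion.

Split $v=v_0+v_++\overline{v_+}$ according to the zero, positive and negative spectrum of $\cT$. Calabi's identity \cite{Ca85} reads $\|\cD\bar f\|^2=\|\cD f\|^2+2\langle\cT f,f\rangle$. It yields
\[
Q(v)=\|\cD v_0\|^2+2\|\cD v_+\|^2 .
\]
If $v\perp\cV$, then $v$ is orthogonal to $\ker\cD$. So are $v_0$ and $v_+$, since $\cT$ preserves $\ker\cD$. The elliptic estimate for $\cD^*\cD$ now gives $\kappa$.
\end{proof}

\section{The Estimate for the Volume Form}

Write $h(u)=\|(\omega_u^n/\omega^n)^{1/2}-1\|$. This is the Hellinger distance between $\omega_u^n$ and $\omega^n$. The last ingredient we need is

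\begin{prop}\label{pr:volume}
For every $u\in\cH$ there is $\sigma\in G$ with $h(\sigma\cdot u)\le C\epsilon(u)$.
\end{prop}

We first fix the gauge.

\begin{lemm}\label{le:slice}
If $u\in\cH$ and $h(u)$ is small, there are $\sigma\in G$ within distance $Ch(u)$ of the identity and a constant $c$ such that $\sigma\cdot u+c\perp\cV$. In particular $h(\sigma\cdot u)\le Ch(u)$.
\end{lemm}

\begin{proof}
Normalize $\int u\,\omega^n=0$. By Lemma \ref{le:hel}, $\|u\|_{L^1}\le C\|\Delta u\|_{L^1}\le Ch(u)$. Let $e_j=\re f_j$, with $f_j\in\ker\cD$, be an orthonormal basis of the functions of mean zero in $\cV$. Put $\sigma^x=\exp\re\nabla^{1,0}\sum_jx_jf_j$ and consider the map
\[
x\mapsto\Big(\int_M(\sigma^x\cdot u)\,e_j\,\omega^n\Big)_j .
\]
For $u=0$ it vanishes at the origin, and its differential there is the identity. A change of variables shows that for general $u$ it differs from this map by $O(\|u\|_{L^1})$ in $C^1$. So it has a zero $x=O(h(u))$.
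\end{proof}

Small $h(u)$ does not bound $d_2(u,0)$, so we cannot usefully take $w=0$ in (\ref{eq:slope}). We use a competitor that retains the very negative part of $u$.

\begin{lemm}\label{le:local}
There is $\tau>0$ with the following property. If $u\in\cH$, $u\perp\cV$ and $h(u)$ is small, then $w=P(0,u+\tau)$ satisfies
\[
\bN(u)-\bN(w)\ge c\,h(u)^2,\qquad d_2(u,w)\le Ch(u).
\]
\end{lemm}

\begin{proof}
If $h(u)=0$, then $u=w=0$. Fix $\tau\in(0,1)$ and take any sequence of potentials $u\perp\cV$ with $0<h=h(u)\to0$. We omit the index and pass to subsequences freely. It suffices to prove that
\begin{equation}\label{eq:goal}
\liminf\frac{\bN(u)-\bN(w)}{h^2}\ge\kappa-C\sqrt\tau,\qquad \limsup\frac{d_2(u,w)}h\le C .
\end{equation}
In this proof $C$ is independent of $\tau$ and of the sequence, and inequalities are asserted for large index.

\smallskip\noindent{\it Step 1: the linearized limit.}
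Let $F=\omega_u^n/\omega^n$ and $f=2(\sqrt F-1)/h$, so that $\|f\|=2$. We have
\begin{equation}\label{eq:expand}
\Delta u\;\omega^n=hf\,\omega^n+O(\varrho^2)\mu_u,\qquad
\mu_u=(2^n+2^{n-1}hf)\,\omega^n+O(\varrho^2)\mu_u .
\end{equation}
This is Taylor's formula where $\varrho<1$, and it is trivial elsewhere. By Lemma \ref{le:hel}, the errors have mass $O(h^2)$. Also $\mu_u\le C\omega^n+\varrho^2\mu_u$, so for every Borel set $Y$,
\begin{equation}\label{eq:sets}
\mu_u(Y)\le C(\vol Y+h^2).
\end{equation}
We may therefore assume that $u/h\to v$ in $L^1$ and $f\to\Delta v$ weakly in $L^2$. Here $v\in W^{2,2}$, $v\perp\cV$ and $\|\Delta v\|\le2$. By Hartogs' lemma, $\sup u\to0$. As $u-\sup u\le w\le u+\tau$, we get $|u-w|\le\tau$.

Let $Z=\{u\le-\tau/2\}$. Recall two standard estimates for the Monge--Amp\`ere capacity \cite{GZ}: $\vol\le C\,{\rm Cap}^5$, and
\[
t^n\,{\rm Cap}\{u<-t'-t\}\le\int_{\{u<-t'\}}\omega_u^n\qquad(0<t\le1,\ t'>0).
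\]
Take $t=t'=\tau/5$. By (\ref{eq:sets}) and $\|u\|_{L^1}\le Ch$, the right side is $O(h/\tau)$. Hence
\begin{equation}\label{eq:Z}
\vol Z\le h^4,\qquad \mu_u(Z)\le Ch^2 .
\end{equation}

\smallskip\noindent{\it Step 2: the entropy.}
Let $D=\{w=u+\tau\}\subset Z$ and $D'=\{w=0\}$, and put
\[
m=\int_D\omega_u^n\le Ch^2,\qquad H'=\int_{M\setminus D}\Phi(F)\,\omega^n .
\]
By (F4), $\omega_w^n$ equals $\omega_u^n$ on $D$, equals $\omega^n$ on $D'$, and vanishes elsewhere. Thus
\begin{equation}\label{eq:contact}
\vol(M\setminus D')\le m,\qquad H(u)-H(w)\ge H'-m .
\end{equation}

We claim that $m=o(h^2+H')$, and we may assume $m>0$. Let $w_1=P(0,u+\tau/2)$, with corresponding contact sets $D_1\subset Z$ and $D_1'$. Then $k=w-w_1$ takes values in $[0,\tau/2]$. It equals $\tau/2$ on $D$ and $0$ on $D_1'$. By (F4),
\[
\omega_{w_1}^n-\omega_w^n\le{\bf 1}_{Z\setminus D}\,\omega_u^n,\qquad \vol(M\setminus D'_1)\le Ch^2 .
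\]
By Yau's theorem, choose $\psi\in\cH$ with $\sup\psi=0$ and $\omega_\psi^n\ge(2m)^{-1}\omega_u^n$ on the compact set $D$. Let $\Theta=\sum_{j=0}^{n-1}\omega_w^j\wedge\omega_{w_1}^{n-1-j}$. Integration by parts gives
\[
\int_Mk\,\omega_\psi\wedge\Theta=\int_Mk\,\omega\wedge\Theta+\int_M(-\psi)(\omega_{w_1}^n-\omega_w^n).
\]
We estimate the three terms in turn. On $D$ we have $\Theta=n\omega_u^{n-1}$, so the left side is at least $\frac12n\tau(2m)^{-1/n}m$. The measure $\omega\wedge\Theta$ has mass $n$ and equals $n\omega^n$ on $D_1'$, so the first term on the right is at most $Ch^2$. Next choose a uniform $\alpha>0$ with $\int e^{-2\alpha\psi}\omega^n\le C$ \cite{Ti}. By the inequality $xy\le\Phi(x)+e^y$ and (\ref{eq:Z}), the last term is at most
\[
\alpha^{-1}\Big(H'+\int_Ze^{-\alpha\psi}\omega^n\Big)\le C(H'+h^2).
\]
Thus $\tau m\le Cm^{1/n}(H'+h^2)$, which proves the claim.

Since $\Phi(F)\ge(\sqrt F-1)^2$, we have $H'\ge h^2-m-\vol D$. With the claim, this gives $\liminf H'/h^2\ge1$. On the set $\{|\sqrt F-1|\le h^{1/2}\}\setminus D$, whose volume tends to $1$, we have $\Phi(F)=(\frac12+o(1))h^2f^2$. So also $\liminf H'/h^2\ge\frac12\|\Delta v\|^2$. A convex combination of these two bounds, with (\ref{eq:contact}) and the claim, gives
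\begin{equation}\label{eq:entropy}
\liminf\frac{H(u)-H(w)}{h^2}\ge\kappa+\frac{1-\kappa}2\|\Delta v\|^2 .
\end{equation}

\smallskip\noindent{\it Step 3: the terms of lower order.}
Take a smooth convex function $\chi\ge-2\tau$ with $0\le\chi'\le1$ and $\chi(x)=x$ for $x\ge-\tau$. Then $u'=\chi(u)$ lies in $\cH$. It satisfies $u\le u'$ and $|u'|\le2\tau$, and it equals $u$ off $Z$. By (\ref{eq:Z}), $\mu_{u'}-\mu_u$ has total variation at most $Ch^2$. Since $u$ is bounded in $L^2$, we also have $\|u'-u\|_{L^1}\le Ch^2$. By (\ref{eq:expand}),
\[
\|\bar\partial u'\|^2\le J(u',0)\le Ch\|u'\|+Ch^2 .
\]
Hence $u'/h$ is bounded in $W^{1,2}$ and converges to $v$ in $L^2$.

Let $v'$ be a finite sum of eigenfunctions of $\Delta$. Using (\ref{eq:expand}) again,
\[
\limsup h^{-2}J(u',hv')\le2^{n-1}\|\bar\partial(v-v')\|^2+C\tau .
\]
By Lemma \ref{le:hessian}, $\liminf h^{-2}K(hv')\ge\frac12Q(v')-\frac12\|\Delta v'\|^2$. Apply Lemma \ref{le:lower}(1) to $u'$ and $hv'$, and then let $v'\to v$ in $W^{2,2}$. We obtain
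\begin{equation}\label{eq:K}
\liminf\frac{K(u')}{h^2}\ge-\frac{1-\kappa}2\|\Delta v\|^2-C\sqrt\tau .
\end{equation}

For $0<t\le1$, the potentials $x_t=(1-t)w+tu$ and $y_t=tu'$ lie in $\cH'$, and $x_t\le y_t$. On $D'$ we have $w=0$ and $u\ge-\tau$, so $x_t=y_t$ and $u-w=u'$ there. By (\ref{eq:sets}) and (\ref{eq:contact}),
\[
\mu_{y_t}(M\setminus D')\le2^n\mu_{u'}(M\setminus D')\le Ch^2 .
\]
Lemma \ref{le:lower} therefore gives
\begin{align*}
K(u)-K(w)-K(u')&=\int_0^1\Big[(dK_{x_t}-dK_{y_t})(u-w)+dK_{y_t}(u-w-u')\Big]dt\\
&\ge-C\tau h^2 .
\end{align*}
Together with (\ref{eq:entropy}) and (\ref{eq:K}), this proves the first half of (\ref{eq:goal}).

For the second half, use (F1) and split the integral over $D'$ and its complement:
\[
d_2(u,w)^2\le C\int_M(u-w)^2(\omega_u^n+\omega_w^n)\le C\int_Mu'^2\mu_u+Ch^2\le Ch^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:volume}]
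For $u\in\cE^2$ of finite entropy, put $\delta(u)=\inf_{\sigma\in G}h(\sigma\cdot u)$. By Lemmas \ref{le:slice} and \ref{le:local} and the invariance of $\bN$, there is $\eta>0$ with the following property. If $u\in\cH$ and $\delta(u)<\eta$, there are $\sigma\in G$ and $w\in\cE^2$ with
\begin{equation}\label{eq:near}
\bN(u)-\bN(w)\ge c\,h(\sigma\cdot u)^2,\qquad d_2(u,w)\le Ch(\sigma\cdot u).
\end{equation}
For such $u$ the proposition follows from (\ref{eq:slope}). It is trivial when $\epsilon(u)$ is bounded away from zero, since $h\le\sqrt2$. So we only have to show that $\delta(u)<\eta$ when $\epsilon(u)$ is small.

Suppose that $u_j\to u$ in $d_2$ and $\bE(u_j)\to\bE(u)<\infty$. Then the volume forms converge weakly and their entropies converge. The entropy is weakly lower semicontinuous, and
\[
\Phi(x)+\Phi(y)-2\Phi\big(\tfrac{x+y}2\big)\ge\tfrac14(\sqrt x-\sqrt y)^2 .
\]
It follows that the volume forms converge in Hellinger distance, so $\delta(u_j)\to\delta(u)$. In particular, $\delta$ is continuous along weak Calabi flows, and along geodesics whose endpoints have finite entropy.

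Let $u\in\cE^2$ have finite entropy and $\delta(u)<\eta$. Approximate it by $u_j\in\cH$ as in (F2), and take $w_j$ from (\ref{eq:near}). Use $\bN(w_j)\ge0$, and also (\ref{eq:slope}) for the pair $u,w_j$. In the limit we obtain
\begin{equation}\label{eq:gap}
\delta(u)^2\le C\bN(u),\qquad \delta(u)\le C\epsilon(u).
\end{equation}
Hence there is $\eta'>0$ such that $\delta(u)\notin[\eta/2,\eta)$ whenever $\bN(u)<\eta'$ or $\epsilon(u)<\eta'$.

Suppose first that $\bN(u)<\eta'$. Since $\bE$ is convex and $B$ is $a$-Lipschitz, for $0\le t\le1$ we have
\[
\bN(\gamma^T_{tT})\le(1-t)\bN(u)+t\,\big(a\,d_2(u,o_T)-a^2T-B(u)\big).
\]
For large $T$ this is less than $\eta'$. As $\delta(o_T)=0$, continuity gives $\delta(u)<\eta/2$.

Finally, suppose that $u\in\cH$ and $\epsilon(u)<\eta'$. Let $c_t$ be the weak Calabi flow from $u$. Then $\epsilon(c_t)$ is nonincreasing, and almost everywhere
\[
\frac d{dt}\bN(c_t)\le-\ell(c_t)^2+a\,\ell(c_t)\le-\tfrac12\epsilon(c_t)^2 .
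\]
Since $\bN\ge0$, it follows that $\epsilon(c_t)\to0$. By (\ref{eq:slope}) with $w=o_t$ and by (F3),
\[
\bN(c_t)\le\sqrt2\,\epsilon(c_t)\,d_2(u,0)\to0 .
\]
So $\delta(c_t)<\eta/2$ for large $t$. By continuity the same holds at $t=0$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{th:main}]
The second inequality follows from Proposition \ref{pr:garding}, the bound $h\le C\bD$, and the $G$-invariance of $\Ca$. For the first, choose $\sigma$ by Proposition \ref{pr:volume} and replace $\omega'$ by $\sigma^*\omega'$. Then $h^2\le C(\Ca(\omega')-\Ca(\omega))$. Proposition \ref{pr:garding} gives
\[
\bD^2\le\Ca(\omega')-\Ca(\omega)+\tfrac12\bD^2+Ch^2,
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Lp}]
The estimate follows from Theorems \ref{th:main} and \ref{th:sobolev}.

For sharpness, let $n\ge3$. Fix a nonzero $\phi\in C_c^\infty(\CC^n)$ with small Hessian. In local coordinates put $\omega_r=\omega+\ddb\big(r^2\phi(z/r)\big)$. Then $h(\omega_r)\to0$ and $\Ca(\omega_r)-\Ca(\omega)\le Cr^{2n-4}$ as $r\to0$. For some fixed $t\in(0,1)$, the inequality $\omega_r\le e^{2t}\omega$ fails on a set of volume at least $cr^{2n}$.

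Suppose the estimate holds for $\sigma_{(r)}^*\omega_r$, with some $\sigma_{(r)}\in G$. Then $h(\sigma_{(r)}^*\omega_r)\to0$, so $u_r=\sigma_{(r)}^{-1}\cdot0$ satisfies $h(u_r)\to0$. By Lemma \ref{le:slice}, a transformation tending to the identity moves $u_r$ into $\cV^\perp$, up to a constant. Since $\bN(u_r)=0$, Lemma \ref{le:local} shows that the resulting potential is zero. Hence $\omega_{u_r}\to\omega$ smoothly.

It follows that $\varrho\ge t$ for the pair $(\omega_r,\omega_{u_r})$ on a set of volume at least $cr^{2n}$. Pulling back by $\sigma_{(r)}$, we get $r^{4n/p}\le Cr^{2n-4}$ for small $r$. This forces $p(n-2)\le2n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:excision}]
Replace $\omega'$ by $\sigma^*\omega'$ and take $p=2n/(n-2)$. In the notation of Section 3, $\bD\le Cr^{n-2}$ and $m\le Cr^{2n}$. Put $t_0=\log\cosh(t/2)$, and allow the constants to depend on $t$. For $t'\in[t_0/2,t_0]$, the set $Z=\{\Psi>t'\}$ has $\mu(Z)\le Cr^{2n}$, and $e^{-t}\omega\le\omega'\le e^t\omega$ outside it.

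Lemma \ref{le:moser} did not use the smallness of $m$. Together with the Cauchy--Schwarz inequality it gives
\[
\int_{\{t_0/2<\Psi<t_0\}}|\nabla\Psi|\,\omega^n\le C(\bD\,m^{1/2})^{1/2}m^{1/2}\le Cr^{2n-1}.
\]
By the coarea formula, some regular value $t'$ gives the area bound. It holds for both metrics because they are equivalent on $\partial Z$.
\end{proof}

We end with the example mentioned in Section 1. It uses the momentum form of Calabi's construction \cite[Chapter 4]{Sz}. Fix a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ outside $(1,4)$ and to $0$ on $[2,3]$. For $0<\delta<1$, put $k=\delta+(1-\delta)\zeta$. Consider the metric $\ddb f(\log|z|^2)$ on $\CC^n$ for which $x=f'$ satisfies $f''=xk(x)$, and whose potential is $|z|^2$ for $|z|\ge2$. Its scalar curvature is
\[
\frac{n(n-1)}x-x^{1-n}(x^nk)''.
\]
This is supported in $\{1\le x\le4\}$ and bounded independently of $\delta$. The region $\{x\le1\}$ has fixed volume. There the metric is $\lambda$ times the Euclidean one, where
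\[
\log\lambda=\int_1^4\Big(\frac1k-1\Big)\frac{dx}x\longrightarrow\infty\qquad(\delta\to0).
\]
Scale lengths by $r$ and insert the result into a flat torus of dimension $n\ge3$, on which $G$ acts by isometries. The Calabi energy is $O(r^{2n-4})$, while the entropy is at least $cr^{2n}\log\lambda-1$. Choosing $\delta$ small in terms of $r$ gives a minimizing sequence with unbounded entropy. In particular, $\varrho$ cannot be replaced by $|\log A|$ in Theorem \ref{th:main}.

\begin{thebibliography}{99}

\bibitem{BM} S. Bando and T. Mabuchi, Uniqueness of Einstein K\"ahler metrics modulo connected group actions. {\em Adv. Stud. Pure Math.}, 10 (1987), 11--40.

\bibitem{BB} R. Berman and B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics. {\em J. Amer. Math. Soc.}, 30 (2017), 1165--1196.

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties. {\em J. Reine Angew. Math.}, 751 (2019), 27--89.

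\bibitem{BDL1} R. Berman, T. Darvas and C. H. Lu, Convexity of the extended K-energy and the large time behavior of the weak Calabi flow. {\em Geom. Topol.}, 21 (2017), 2945--2988.

\bibitem{BDL2} R. Berman, T. Darvas and C. H. Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 53 (2020), 267--289.

\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality. {\em J. Funct. Anal.}, 100 (1991), 18--24.

\bibitem{BH} M. Bridson and A. Haefliger, {\em Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{CKNS} L. Caffarelli, J. Kohn, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations. II. {\em Comm. Pure Appl. Math.}, 38 (1985), 209--252.

\bibitem{Ca82} E. Calabi, Extremal K\"ahler metrics. In {\em Seminar on Differential Geometry}, Ann. of Math. Studies 102, 1982, 259--290.

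\bibitem{Ca85} E. Calabi, Extremal K\"ahler metrics. II. In {\em Differential Geometry and Complex Analysis}, Springer, 1985, 95--114.

\bibitem{CaCh} E. Calabi and X. X. Chen, The space of K\"ahler metrics. II. {\em J. Diff. Geom.}, 61 (2002), 173--193.

\bibitem{Ch00} X. X. Chen, The space of K\"ahler metrics. {\em J. Diff. Geom.}, 56 (2000), 189--234.

\bibitem{Ch09} X. X. Chen, Space of K\"ahler metrics. III. On the lower bound of the Calabi energy and geodesic distance. {\em Invent. Math.}, 175 (2009), 453--503.

\bibitem{CC} X. X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I): A priori estimates. {\em J. Amer. Math. Soc.}, 34 (2021), 909--936.

\bibitem{CPZ} X. X. Chen, M. P\u aun and Y. Zeng, On deformation of extremal metrics. arXiv:1506.01290.

\bibitem{CT} X. X. Chen and G. Tian, Geometry of K\"ahler metrics and holomorphic foliation by discs. arXiv:math/0409433.

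\bibitem{Da15} T. Darvas, The Mabuchi geometry of finite energy classes. {\em Adv. Math.}, 285 (2015), 182--219.

\bibitem{Da17} T. Darvas, The Mabuchi completion of the space of K\"ahler potentials. {\em Amer. J. Math.}, 139 (2017), 1275--1313.

\bibitem{DR} T. Darvas and Y. Rubinstein, Kiselman's principle, the Dirichlet problem for the Monge--Amp\`ere equation, and rooftop obstacle problems. {\em J. Math. Soc. Japan}, 68 (2016), 773--796.

\bibitem{DEFFL} J. Dolbeault, M. Esteban, A. Figalli, R. Frank and M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. arXiv:2209.08651.

\bibitem{Do01} S. K. Donaldson, Scalar curvature and projective embeddings. I. {\em J. Diff. Geom.}, 59 (2001), 479--522.

\bibitem{Do05} S. K. Donaldson, Lower bounds on the Calabi functional. {\em J. Diff. Geom.}, 70 (2005), 453--472.

\bibitem{FJM} G. Friesecke, R. James and S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. {\em Comm. Pure Appl. Math.}, 55 (2002), 1461--1506.

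\bibitem{GZ} V. Guedj and A. Zeriahi, {\em Degenerate Complex Monge--Amp\`ere Equations}. EMS Tracts in Mathematics 26, 2017.

\bibitem{He} W. He, On Calabi's extremal metric and properness. {\em Trans. Amer. Math. Soc.}, 372 (2019), 5595--5619.

\bibitem{Ho} L. H\"ormander, {\em An Introduction to Complex Analysis in Several Variables}. Third edition, North-Holland, 1990.

\bibitem{Ko} S. Ko\l odziej, The complex Monge--Amp\`ere equation. {\em Acta Math.}, 180 (1998), 69--117.

\bibitem{LW} H. Li and B. Wang, Calabi-energy sublevels, K-stability and Calabi flow. arXiv:2611.14189.

\bibitem{Liu} F.-C. Liu, A Luzin type property of Sobolev functions. {\em Indiana Univ. Math. J.}, 26 (1977), 645--651.

\bibitem{Ma} U. Mayer, Gradient flows on nonpositively curved metric spaces and harmonic maps. {\em Comm. Anal. Geom.}, 6 (1998), 199--253.

\bibitem{RWN} J. Ross and D. Witt Nystr\"om, Harmonic discs of solutions to the complex homogeneous Monge--Amp\`ere equation. {\em Publ. Math. IH\'ES}, 122 (2015), 315--335.

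\bibitem{St} J. Streets, The consistency and convergence of K-energy minimizing movements. {\em Trans. Amer. Math. Soc.}, 368 (2016), 5075--5091.

\bibitem{Sz} G. Sz\'ekelyhidi, {\em An Introduction to Extremal K\"ahler Metrics}. Graduate Studies in Mathematics 152, 2014.

\bibitem{Ti} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$. {\em Invent. Math.}, 89 (1987), 225--246.

\bibitem{TW} V. Tosatti and B. Weinkove, The Calabi flow with small initial energy. {\em Math. Res. Lett.}, 14 (2007), 1033--1039.

\bibitem{Yau} S. T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I. {\em Comm. Pure Appl. Math.}, 31 (1978), 339--411.

\end{thebibliography}

\end{document}
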